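\documentclass[11pt]{article}
\usepackage{fullpage,times}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsfonts,amsmath,amssymb,enumitem,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\F}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\capa}{\mathrm{cap}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\secref}[1]{Sec.~\ref{#1}}
\renewcommand{\eqref}[1]{Eq.~(\ref{#1})}
\newcommand{\lemref}[1]{Lemma~\ref{#1}}
\newcommand{\thmref}[1]{Thm.~\ref{#1}}

\title{Explicit Time-Invariant Convolutional Codes Achieve Capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give explicit time-invariant convolutional codes, for every fixed number of inputs and outputs, whose bit error probability vanishes on every binary memoryless symmetric channel with capacity above their rate. Previous coding theorems for this class choose the taps at random. At rate $1/2$, we show that the truncations of a systematic encoder achieve capacity if and only if its tap sequence is not eventually periodic. Moreover, every family of rate-$1/2$ codes with unbounded column distances achieves capacity, including the codes with optimum distance profile. If these distances grow linearly, the error is exponentially small in the memory. The results follow from an exact formula for the equivocation of an arbitrary convolutional code, which we derive using generating functions.
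\end{abstract}

\section{Introduction}

Convolutional codes are among the oldest and most widely deployed error-correcting codes. Their encoder is a fixed linear filter, which adds up delayed copies of the message. For example, given a set of delays $D\subseteq\{0,1,2,\ldots\}$ and a memory $m$, a systematic encoder of rate $1/2$ maps the message bits $u_0,u_1,\ldots$ to the pairs
\begin{equation}\label{eq:encoder}
c_t=\Big(u_t~,~\sum_{\tau\in D,~\tau\le m}u_{t-\tau}\Big),
\end{equation}
where addition is modulo $2$ and $u_t=0$ for $t<0$. Since the work of Elias \cite{elias}, it has been known that convolutional codes reach the Shannon capacity when the taps are chosen \emph{at random}. However, the argument does not say which taps are good. The codes used in practice are selected by distance criteria, and the usual union bounds do not connect these criteria to capacity.

This leaves two basic questions. Can one write down a time-invariant encoder, with a fixed number $k$ of inputs and $n$ of outputs, which achieves capacity as its memory grows? And do the classical distance criteria suffice for this? To the best of our knowledge, both have remained open, even for $k=1$ and $n=2$. (Fixing $k,n$ is essential, since any block code is a convolutional code with large $n$.)

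We answer the first question positively for all $0<k<n$, and the second for rates $(n-1)/n$. For the encoder in \eqref{eq:encoder}, the answer is
\[
\text{capacity is achieved as $m\to\infty$}\quad\Longleftrightarrow\quad \text{$D$ is not eventually periodic.}
\]
Here, achieving capacity means that the bit error probability of optimal decoding tends to zero, on every binary memoryless symmetric (BMS) channel whose capacity exceeds the rate. Thus one may take $D$ to be the squares, the primes or the powers of two, with no knowledge of the channel. In more detail:
\begin{itemize}[leftmargin=*]
\item For general $k,n$, we give an algebraic condition on the generator under which the mutual information per transmitted bit is exactly the minimum of the rate and the capacity. We exhibit generators in closed form which satisfy it (\thmref{thm:capacity} and \thmref{thm:examples}).
\item At rate $(n-1)/n$, the condition holds whenever the column distances are unbounded. In particular, rate-$1/2$ codes with optimum distance profile achieve capacity (\thmref{thm:examples}).
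\item For the powers of two, the number of taps needed is polynomial in the inverse of the gap to capacity and of the error probability (\thmref{thm:taps}).
\item At rate $(n-1)/n$, linear growth of the column distances, with any positive slope, yields an error probability exponentially small in $m$ on every BMS channel with capacity above the rate. This gives vanishing \emph{block} error under Viterbi decoding (\thmref{thm:exponential}).
\end{itemize}
We do not determine the best error exponent. Also, as usual for these codes, optimal decoding takes time linear in the message length but exponential in the memory.

Our use of generating functions resembles that of Arjevani, Shamir and Srebro \cite{ass} for gradient descent with delays. They turn a noisy recursion with delayed terms into an identity between formal power series, and read its long-run behavior from the algebra of the resulting generating function. In their setting this function is rational, and what matters is the location of its poles. In ours the coefficients are bits, and what matters is whether the function is rational at all: we show that a code can lose more information than counting forces it to only through a rational relation. \secref{sec:framework} develops this, \secref{sec:capacity} and \secref{sec:exponential} derive the coding theorems, and the longer proofs appear in the appendices.

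\subsection*{Related Work}

The coding theorem for convolutional codes is due to Elias \cite{elias}, and Viterbi \cite{viterbi} obtained sharp exponents at high rates for random time-varying codes. The results closest to ours concern time-invariant codes. Shulman and Feder \cite{sf} bound their error exponent, and Sukhavasi and Hassibi \cite{sh} prove exponential decay of the error with the decoding delay. Both average over random generators. For individual codes there is an extensive algebraic and distance theory \cite{forney,jz}, in which representing the encoder by power series is standard. Codes with optimum distance profile were introduced by Johannesson \cite{johannesson}.

Explicit capacity-achieving codes are known in other classes, including polar codes \cite{arikan} and Reed--Muller codes \cite{kudekar,rp,as}. Our bit error criterion is the one used in \cite{rp}. The proofs for Reed--Muller codes rely on a large symmetry group, whereas a convolutional code need only have its time shifts. Spatially coupled LDPC codes \cite{kru} are convolutional in structure, but their number of bits per time step tends to infinity.

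Several of our ideas come from fractal geometry. Hochman \cite{hochman} used the growth of entropy under convolution to prove Furstenberg's conjecture on irrational projections of the one-dimensional Sierpi\'nski gasket. Our rate-$1/2$ result is an analogue for power series, and \lemref{lem:visible} plays the role of his saturated subspaces \cite{hochmand}. Studying convolutions digit by digit goes back at least to Lindenstrauss, Meiri and Peres \cite{lmp}. To avoid Diophantine assumptions we take limits of approximate relations, as Rapaport \cite{rapaport} does. The condition in \eqref{eq:balanced} below has the form of Schmidt's condition for systems of linear forms \cite{schmidt}. None of these results is used as a black box.

\section{Framework and Generating Functions over the Binary Field}\label{sec:framework}

Let $\F$ be the field with two elements, $\OO=\F[[z]]$ the ring of formal power series, and $\KK=\F((z))$ its field of fractions. We identify a sequence of \emph{frames} $x_t\in\F^n$ with its generating function $x=\sum_{t\ge0}x_tz^t\in\OO^n$, so that a delay is a multiplication by $z$. We write $x_{<L}=\sum_{t<L}x_tz^t$ and $x_{[i,j)}=(x_i,\ldots,x_{j-1})$. Logarithms are in base $2$, and $h_2$ is the binary entropy function.

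A \emph{code} of rate $R=k/n$ is a $k$-dimensional subspace $C\subseteq\KK^n$, and its codewords are the elements of $C^\circ=C\cap\OO^n$. An encoder $u\mapsto uG$, where $G\in\OO^{k\times n}$ and $G(0)$ has rank $k$, produces exactly the codewords of the row space of $G$. We call a code \emph{rational} if it is spanned by polynomial vectors, and this includes $\{0\}$ and $\KK^n$. Encoders with finite memory give rational codes. The other codes arise as their limits.

The module $\OO^n/C^\circ$ is torsion-free, hence free of rank $r=n-k$. Therefore $C$ has a \emph{parity-check matrix} $P\in\OO^{r\times n}$, which maps $\OO^n$ onto $\OO^r$ with kernel $C^\circ$. (Being onto is equivalent to $P(0)$ having rank $r$.) The first $L$ frames of the codewords form the binary linear code
\[
C_L~=~\{c_{<L}:c\in C^\circ\}~=~\{x:\deg x<L,~Px\equiv0 \bmod z^L\},
\]
of length $nL$ and dimension $kL$. Two codes \emph{agree to order $T$} if $C_T=C'_T$. A sequence of codes \emph{converges} to $C$ if, for each $T$, its members eventually agree with $C$ to order $T$. Every sequence has a convergent subsequence, by a diagonal argument on the coefficients of the parity-check matrices.

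Now let $(X_t,Y_t)_{t\ge0}$ be i.i.d.\ pairs, where $X_t\in\F^n$ and $Y_t$ is arbitrary side information. Put $Y=(Y_t)_{t\ge0}$ and $h=H(X_0\mid Y_0)$, and let $S=PX$ be the generating function of the syndrome. The quantity we study is the \emph{equivocation}
\[
E_L(C)~=~H(X_{<L}\mid S_{<L},Y).
\]
Knowing $S_{<L}$ amounts to knowing the coset $X_{<L}+C_L$, so $E_L(C)$ depends on $C$ only through $C_L$.

To analyze it, we split the series at time $L$. Write $X=X_{<L}+z^LX'$ and $Y'=(Y_t)_{t\ge L}$, and define $U,V\in\OO^r$ by $PX_{<L}=S_{<L}+z^LU$ and $V=PX'$. Then
\begin{equation}\label{eq:split}
S~=~S_{<L}+z^L\,(U+V).
\end{equation}
The series $U$ is the delayed effect of the first $L$ frames. The pair $(V,Y')$ has the same law as $(S,Y)$, and is independent of $(X_{<L},Y_{<L})$.

Let $\sigma_t=H(S_t\mid S_{<t},Y)$. Conditioning further on $X_0$ and using \eqref{eq:split} with $L=1$ gives $\sigma_{t+1}\ge\sigma_t$. Denote the limit by $\sigma$. By the chain rule, $E_L(C)=\sum_{t<L}(h-\sigma_t)$. Hence $\sigma\le h$, and
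\begin{equation}\label{eq:monotone}
\frac{E_L(C)}{L}~~\text{is non-increasing in $L$, with limit}~~e(C):=h-\sigma .
\end{equation}
If $C\subseteq C'$, then $C_L$ has index $2^{L(\dim C'-\dim C)}$ in $C'_L$, so
\begin{equation}\label{eq:nested}
e(C)~\le~e(C')~\le~e(C)+\dim C'-\dim C .
\end{equation}
We call a code $C$ \emph{rigid} if both of the following hold:
\begin{enumerate}[label=(\roman*)]
\item $e(C')<e(C)+\dim C'-\dim C$ for every code $C'\supsetneq C$.
\item $e(C')<e(C)$ for every code $C'\subsetneq C$.
\end{enumerate}
The main step of the paper is the next lemma, proved in Appendix~\ref{app:rigid}.

\begin{lemma}\label{lem:rigid}
Every rigid code is rational.
\end{lemma}

The reason is roughly as follows. Since $\sigma_t$ converges, adding $U$ to $V$ in \eqref{eq:split} hardly increases the entropy. Under (i), this is only possible if $U$ is nearly determined by $(S_{<L},Y)$. So the words which the decoder confuses differ by polynomial vectors $d$ for which $Pd$ vanishes to an order far above $\deg d$. Under (ii), these vectors must span $C$.

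To apply the lemma, fix $C$ and define $\Psi(K)=e(K)-\dim K+\dim(K\cap C)$ for any code $K$. By \eqref{eq:nested},
\[
\Psi(K)~\le~e(K\cap C)~\le~e(C)~=~\Psi(C).
\]
Start from $K=C$, and as long as $K$ is not rigid, replace it by a code $K'$ which violates (i) or (ii). This never decreases $\Psi$. Indeed, in the first case $e(K)-\dim K$ is unchanged and $K\cap C$ can only grow. In the second case $e(K)$ is unchanged, and $\dim K-\dim(K\cap C)$, which is the dimension of the image of $K$ in $\KK^n/C$, can only shrink. Moreover, each replacement raises $e(K)-\frac12\dim K$ by at least $\frac12$, and this quantity lies in $[-n/2,n/2]$. The process therefore stops at a rigid code $K$ with $\Psi(K)=e(C)$. By \lemref{lem:rigid}, this proves the following formula.

\begin{theorem}\label{thm:formula}
For every code $C\subseteq\KK^n$ and every law of $(X_0,Y_0)$,
\[
e(C)~=~\max_{K\text{ rational}}~\big\{\,e(K)-\dim K+\dim(K\cap C)\,\big\}.
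\]
\end{theorem}

\section{Achieving Capacity}\label{sec:capacity}

We now specialize to a BMS channel $W$, namely a binary-input memoryless channel with an involution of the outputs which exchanges $W(\cdot\mid0)$ and $W(\cdot\mid1)$. Let $X_t$ be uniform on $\F^n$, and let $Y_t$ be the result of sending its bits through $W$. By symmetry, all cosets of $C_L$ have the same equivocation. Thus $E_L(C)$ is the entropy of a uniformly random word of $C_L$ given the channel output.

Call a code $C$ of rate $R\in(0,1)$ \emph{balanced} if
\begin{equation}\label{eq:balanced}
\dim(K\cap C)~\le~R\cdot\dim K\qquad\text{for every rational code $K$.}
\end{equation}
A word of $K_L$ is determined by a fixed set of $L\dim K$ of its bits, and each bit has entropy $1-\capa(W)$ given its own output. Hence $e(K)\le(1-\capa(W))\dim K$. For balanced $C$, each term in \thmref{thm:formula} is then at most $(R-\capa(W))\dim K$, with equality for $K=\{0\}$ and $K=\KK^n$. It follows that
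\begin{equation}\label{eq:equivocation}
e(C)~=~n\cdot\max\{0,\,R-\capa(W)\}.
\end{equation}

Next, we pass from equivocation to errors, by an area argument of the kind used in \cite{kudekar,rp}. For a code $C'$, let $Z$ be uniform on $C'_N$, with bits $Z^j$ and channel outputs $O^j$, $j=1,\ldots,nN$. Let $\err(C',N)$ be the error probability of the maximum a posteriori (MAP) estimate of $Z^j$, averaged over $j$. For a systematic encoder, the average over the message bits is at most $n/k$ times larger. Let $W_\eta$ be $W$ followed by an erasure with probability $\eta$, and let $E_N^\eta$ be the equivocation for $W_\eta$. Writing $A$ for the erased set and $O^{\sim j}$ for all outputs except $O^j$,
\begin{equation}\label{eq:area}
E^\eta_N(C')~\ge~I(Z;O^A\mid O^{A^c},A)~\stackrel{(a)}{\ge}~\eta\sum_{j}I(Z^j;O^j\mid O^{\sim j})~\stackrel{(b)}{\ge}~2\eta\,\capa(W)\,nN\cdot\err(C',N).
\end{equation}
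Step $(a)$ is the chain rule, together with the fact that for $j\notin B$, the quantity $I(Z;O^j\mid O^B)=I(Z^j;O^j)-I(O^B;O^j)$ decreases as $B$ grows. For $(b)$, the mutual information across $W$ under the input law $(\pi,1-\pi)$ is concave in $\pi$, and so is at least $2\min\{\pi,1-\pi\}\capa(W)$. We apply this with $\pi=\Pr(Z^j=1\mid O^{\sim j})$, and note that $\E\min\{\pi,1-\pi\}$ is at least the MAP error of bit $j$.

If $\capa(W)>R$, choose $\eta>0$ such that $\capa(W_\eta)=(1-\eta)\capa(W)>R$. By \eqref{eq:equivocation}, $E_T^\eta(C)/T$ is as small as we wish for large $T$. By \eqref{eq:monotone}, it bounds $E_N^\eta(C')/N$ for every $N\ge T$ and every $C'$ which agrees with $C$ to order $T$. Combined with \eqref{eq:area}, this gives:

\begin{theorem}\label{thm:capacity}
Let $C$ be a balanced code of rate $R$, and let $W$ be a BMS channel.
\begin{itemize}[leftmargin=*]
\item The mutual information between a uniform word of $C_L$ and the channel output, divided by $nL$, tends to $\min\{R,\capa(W)\}$.
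\item If $\capa(W)>R$, then for every $\delta>0$ there is $T$ such that $\err(C',N)\le\delta$ for all $N\ge T$ and all codes $C'$ which agree with $C$ to order $T$.
\end{itemize}
\end{theorem}

We say that a sequence $C^{(m)}$ of codes of rate $R$ \emph{achieves capacity} if $\err(C^{(m)},N_m)\to0$ for every BMS channel with $\capa(W)>R$ and every sequence $N_m\to\infty$. By \thmref{thm:capacity} and passing to subsequences, this holds whenever all limit points of $C^{(m)}$ are balanced.

It remains to recognize balanced codes. Recall that the \emph{column distance} $d_L(C)$ is the least Hamming weight of a word in $C_L$ whose first frame is nonzero. A code of memory $m$ has an \emph{optimum distance profile} if $(d_1,\ldots,d_{m+1})$ is lexicographically maximal among codes with the same $k,n,m$. The following is proved in Appendix~\ref{app:examples}.

\begin{theorem}\label{thm:examples}
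The following hold as $m\to\infty$:
\begin{itemize}[leftmargin=*]
\item For any $0<k<n$, the codes generated by $(I_k\mid M)\bmod z^{m+1}$ achieve capacity, where
\[
M_{ab}~=~\sum_{j\ge1}z^{\,2^{(a-1)(n-k)+b}\cdot j!}\qquad(1\le a\le k,~~1\le b\le n-k).
\]
\item The codes in \eqref{eq:encoder} achieve capacity if and only if $D$ is not eventually periodic.
\item Codes $C^{(m)}\subseteq\KK^n$ of dimension $n-1$ achieve capacity if $\lim_{L\to\infty}\liminf_{m}d_L(C^{(m)})=\infty$. In particular, for $n=2$, codes of memory $m$ with optimum distance profile achieve capacity.
\end{itemize}
\end{theorem}

These statements give no rate of convergence, and a uniform rate is impossible, since $D$ may look periodic for an arbitrarily long time. For a specific generating function, however, the proof can be made effective (see Appendix~\ref{app:taps}).

\begin{theorem}\label{thm:taps}
There is an absolute constant $c_0$ with the following property. Let $\capa(W)\ge\frac12+\gamma$ with $\gamma>0$, let $\delta\in(0,1)$, and let $C'$ be generated by $\big(1,\sum_{j<J}z^{2^j}\big)$. If
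\[
J~\ge~\frac{c_0}{\gamma^6\delta^4}\log\frac{2}{\gamma\delta},
\]
then $\err(C',N)\le\delta$ for all $N\ge2^J$.
\end{theorem}

\section{Exponentially Small Error}\label{sec:exponential}

An encoder with few taps has codewords of low weight, so its error cannot decay exponentially in the memory. We now show that a linear column distance removes this obstacle. The decoder works in two stages. It first degrades the channel slightly, and uses \eqref{eq:equivocation} to produce a list of candidates whose size has an arbitrarily small exponent. It then separates the candidates using the outputs which it had set aside. Appendix~\ref{app:exponential} carries this out.

\begin{theorem}\label{thm:exponential}
Let $C$ be balanced, let $W$ be a BMS channel with $\capa(W)>R$, and let $\alpha>0$. There are $T$, $m_0$ and $\beta>0$ with the following property. If $C'$ agrees with $C$ to order $T$, and $d_m(C')\ge\alpha m$ for some $m\ge m_0$, then for every $N$, the first $N$ frames of any codeword of $C'$ can be recovered from the first $N+m$ output frames with error probability at most
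\[
N\cdot2^{-\beta m}.
\]
For $k=n-1$, the same conclusion holds for every code $C'$ with $d_L(C')\ge\alpha L$ for all $L\le m$, where $m_0$ and $\beta$ depend only on $n,\alpha,W$.
\end{theorem}

For a terminated encoder of memory at most $m$, Viterbi decoding minimizes the average block error, so it satisfies the same bound. Notably, the last condition in the theorem does not involve the channel, and can be checked in time $2^{O(m)}$. With $m$ a suitable multiple of $\log N$, both checking and decoding take time polynomial in $N$, and the block error tends to zero.\appendix

\section{Proof of \lemref{lem:rigid}}\label{app:rigid}

The codes $\{0\}$ and $\KK^n$ are rational, so assume $0<k<n$. We begin with two auxiliary lemmas. For $w\in\OO^r$, $i\ge0$ and $T\ge1$, let $\Delta_i^T(w)$ be the total variation distance between the laws of
\[
\big((S+z^iw)_{<i+T},\,Y\big)\qquad\text{and}\qquad\big(S_{<i+T},\,Y\big).
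\]
It depends on $w$ only through $w_{<T}$. The two laws have the same marginal on $(S_{<i},Y)$. Hence $\Delta_i^T(w)$ is also the expected distance between the conditional law of $S_{[i,i+T)}$ given $(S_{<i},Y)$ and its translate by $w_{<T}$.

\begin{lemma}\label{lem:visible}
If $C$ satisfies (i), there are $T\ge1$ and $c>0$ such that $\Delta_i^T(w)\ge c$ for all $i\ge0$ and all $w$ with $w_0\ne0$.
\end{lemma}

\begin{proof}
By data processing, $\Delta_i^T(w)$ is non-decreasing in $T$. It is also non-increasing in $i$. Indeed, by \eqref{eq:split} with $L=1$, the two laws defining $\Delta_{i+1}^T(w)$ are obtained from the two laws defining $\Delta_i^T(w)$ by the same random map, which draws an independent $(X_0,Y_0)$. Let $\Delta_\infty^T(w)$ be the limit in $i$.

Suppose that the lemma fails. Then for every $T$, the finite set $\{w_{<T}:w_0\ne0,~\Delta_\infty^T(w)=0\}$ is nonempty, and truncation maps each of these sets into the previous one. By K\"onig's lemma, there is a single $w\in\OO^r$ with $w_0\ne0$ and $\Delta_\infty^T(w)=0$ for all $T$.

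Since $w_0\neq0$, some matrix $Q$, invertible over $\OO$, maps $w$ to the first unit vector. Let $P'$ consist of the last $r-1$ rows of $QP$. It is a parity-check matrix of a code $C'\supset C$ of dimension $k+1$. (If $r=1$, then $P'$ is empty and $C'=\KK^n$.)

Fix $T$, and let $\xi$ be an independent, uniformly random polynomial of degree less than $T$. Each value of $z^i\xi w$ is a sum of some of the series $z^{i+j}w$, $j<T$. By the triangle inequality, translation invariance and convexity, the distance between the laws of $((S+z^i\xi w)_{<i+T},Y)$ and $(S_{<i+T},Y)$ is at most $\sum_{j<T}\Delta_{i+j}^{T-j}(w)$, which tends to zero as $i\to\infty$. These laws again agree on $(S_{<i},Y)$, and entropy is bounded and uniformly continuous on distributions over $\F^{rT}$. Therefore,
\begin{align*}
T\sigma~&=~\lim_{i\to\infty}H\big((S+z^i\xi w)_{[i,i+T)}\mid S_{<i},Y\big)
~\stackrel{(a)}{\ge}~H\big((S+\xi w)_{<T}\mid Y\big)\\
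&\stackrel{(b)}{=}~T+H\big((P'X)_{<T}\mid Y\big)~=~T+hT-E_T(C').
\end{align*}
In $(a)$ we condition further on $X_{<i}$ and use \eqref{eq:split} with $L=i$. In $(b)$ we multiply by $Q$, which is a bijection modulo $z^T$. After this, $\xi$ makes the first coordinate uniform and independent of $Y$ and of the other coordinates. Dividing by $T$ and letting $T\to\infty$ gives $e(C')\ge e(C)+1$, contrary to (i).
\end{proof}

\begin{lemma}\label{lem:tail}
Suppose that $\Delta_i^T(w)\ge c>0$ for all $w$ with $w_0\ne0$. For any $L\ge1$, let $U$ be as in \eqref{eq:split}. Then there is $q\in[0,1]$ such that
\[
H(U_i\mid U_{<i},S_{<L},Y)\le h_2(q)+q\log(2^r-1)
\qquad\text{and}\qquad
\frac{c^2q^2}{2}\le\sum_{t=i}^{i+T-1}(\sigma_{L+t}-\sigma_t).
\]
\end{lemma}

\begin{proof}
Put $\mathcal A=(U_{<i},S_{<L},Y_{<L})$ and $\mathcal B=(V_{<i},Y')$, and let $\bar U=U_{[i,i+T)}$ and $\bar V=V_{[i,i+T)}$. The pair $(\bar U,\mathcal A)$ is independent of $(\bar V,\mathcal B)$. By \eqref{eq:split}, $\bar U+\bar V=S_{[L+i,L+i+T)}$, and $(\mathcal A,\mathcal B)$ determines $(S_{<L+i},Y)$. Hence
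\[
\mathcal I:=I(\bar U;\bar U+\bar V\mid\mathcal A,\mathcal B)
=H(\bar U+\bar V\mid\mathcal A,\mathcal B)-H(\bar V\mid\mathcal B)
\le\sum_{t=i}^{i+T-1}(\sigma_{L+t}-\sigma_t).
\]
Let $\nu_u$ be the conditional law of $u+\bar V$ given $\mathcal B$, and let $\rho$ be that of $\bar U+\bar V$ given $(\mathcal A,\mathcal B)$. Let $\bar U^*$ be a conditionally independent copy of $\bar U$ given $\mathcal A$, drawn independently of $(V,Y')$. Denote its first entry by $U_i^*$, and put $q=\Pr(U_i\ne U_i^*)$. By Pinsker's inequality, Jensen's inequality and the triangle inequality,
\[
\mathcal I~=~\E\,\mathrm{KL}(\nu_{\bar U}\,\|\,\rho)~\ge~2\big(\E\,\TV(\nu_{\bar U},\rho)\big)^2~\ge~\tfrac12\big(\E\,\TV(\nu_{\bar U},\nu_{\bar U^*})\big)^2 .
\]
Averaging first over $\mathcal B$, which is independent of $(\bar U,\bar U^*)$, shows that the last expectation equals $\E\,\Delta_i^T(\bar U-\bar U^*)\ge cq$. This proves the second claim. For the first,
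\[
H(U_i\mid U_{<i},S_{<L},Y)=H(U_i\mid\mathcal A)=H(U_i\mid\mathcal A,U_i^*)\le H(U_i\mid U_i^*),
\]
and Fano's inequality applies.
\end{proof}

Now let $C$ be rigid. We show that it is rational in three steps.

\paragraph{Approximate relations carry the equivocation.}
Take $T,c$ from \lemref{lem:visible}. The sum in \lemref{lem:tail} is at most $T(\sigma-\sigma_i)$. Thus $H(U_i\mid U_{<i},S_{<L},Y)\to0$ as $i\to\infty$, \emph{uniformly in $L$}. Summing over $i<nL$ gives $H(U_{<nL}\mid S_{<L},Y)=o(L)$. Since $U$ is a function of $X_{<L}$,
\begin{equation}\label{eq:deep}
H(X_{<L}\mid S_{<L},U_{<nL},Y)~=~E_L(C)-o(L)~\ge~e(C)L-o(L).
\end{equation}
Define
\[
\mathcal D_L=\{d\in\F[z]^n:\deg d<L,~Pd\equiv0\bmod z^{(n+1)L}\},
\]
and let $K^{(L)}$ be the rational code spanned by $\mathcal D_L$. Two values of $X_{<L}$ with the same $(S_{<L},U_{<nL})$ differ by an element of $\mathcal D_L$, so they lie in the same coset of $(K^{(L)})_L$. Hence $E_L(K^{(L)})$ is at least the left side of \eqref{eq:deep}. By \eqref{eq:monotone}, for every fixed $\ell$, as $L\to\infty$,
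\begin{equation}\label{eq:approx}
E_\ell(K^{(L)})/\ell~\ge~e(C)-o(1).
\end{equation}

\paragraph{Their spans converge to $C$.}
Choose a basis $d^1,\ldots,d^j\in\mathcal D_L$ of $K^{(L)}$. Some $j\times j$ minor of these vectors is a nonzero polynomial of degree less than $nL$. By Cramer's rule, every $v\in(K^{(L)})^\circ$ is therefore of the form $\sum_ax_ad^a$ with $z^{nL}x_a\in\OO$. It follows that $Pv\equiv0\bmod z^L$, that is, $(K^{(L)})_L\subseteq C_L$.

Consequently, every limit point $K$ of the sequence $K^{(L)}$ is contained in $C$. By \eqref{eq:approx}, it satisfies $E_\ell(K)/\ell\ge e(C)$ for all $\ell$, so $e(K)\ge e(C)$. Condition (ii) now forces $K=C$. Thus $K^{(L)}$ converges to $C$, and in particular $\dim K^{(L)}=k$ for all large $L$.

\paragraph{The spans are eventually constant.}
For large $L$, take a basis $d^1,\ldots,d^k\in\mathcal D_L$ and any $d\in\mathcal D_{L+1}$. Each of these $k+1$ vectors is congruent modulo $z^{(n+1)L}$ to an element of $C^\circ$. Since $\dim C=k$, all their $(k+1)\times(k+1)$ minors are divisible by $z^{(n+1)L}$. But these minors are polynomials of degree at most $(k+1)L\le nL$, so they vanish. Therefore $K^{(L+1)}\subseteq K^{(L)}$, with equality because the dimensions match. Hence $C=K^{(L)}$ for large $L$, and $C$ is rational.\qed

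\section{Proof of \thmref{thm:examples}}\label{app:examples}

We use the following criterion.

\begin{lemma}\label{lem:minors}
If the $k\times k$ minors of $G\in\OO^{k\times n}$ are linearly independent over $\F[z]$, then its row space $C$ is balanced.
\end{lemma}

\begin{proof}
Let $K$ be rational of dimension $n-k$, and append a polynomial basis of $K$ to the rows of $G$. By Laplace expansion, the determinant is a nontrivial combination of the minors of $G$ with polynomial coefficients. It is therefore nonzero, and $K\oplus C=\KK^n$. Every rational code contains, or is contained in, a rational code of dimension $n-k$. Hence $\dim(K\cap C)=\max\{0,\dim K+k-n\}\le\frac kn\dim K$ for all rational $K$.
\end{proof}

\paragraph{The explicit codes.}
The series $\theta=\sum_{j\ge1}z^{j!}$ is transcendental over $\F(z)$, by Liouville's argument. Indeed, suppose $f(\theta)=0$, where $f\in\F[z][x]$ has degree at most $g$ in each variable, and let $\theta_j$ be the $j$'th partial sum. Then $f(\theta_j)$ has degree at most $g(j!+1)$ and is divisible by $z^{(j+1)!}$. So it vanishes for all large $j$, and $f=0$.

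In characteristic two, $M_{ab}=\theta^{2^{(a-1)(n-k)+b}}$. The $k\times k$ minors of $(I_k\mid M)$ are the minors of $M$ of all sizes, including the empty minor $1$. Each is a sum of products of entries, over the matchings between a set of rows and a set of columns. Distinct sets of entries give distinct powers of $\theta$, by uniqueness of binary expansions. The minors are thus nonzero polynomials in $\theta$ with disjoint sets of monomials, and \lemref{lem:minors} applies. The truncated codes converge to this balanced code, so they achieve capacity.

\paragraph{Rate $1/2$.}
Put $a=\sum_{\tau\in D}z^\tau$. If $D$ is not eventually periodic, then $a\notin\F(z)$. By \lemref{lem:minors}, the code generated by $(1,a)$ is balanced, and the codes in \eqref{eq:encoder} converge to it.

Conversely, suppose that $D$ has eventual period $s$. Then $v=(1+z^s)(1,a_{<m+1})$ is a codeword whose weight is at most a constant $b$ independent of $m$. Consider a binary symmetric channel with crossover probability $p\in(0,1/2)$. Even a decoder which is told the transmitted word up to adding $z^tv$ errs on $u_t$ when all bits in the support of $(z^tv)_{<N}$ are flipped. Hence $\err\ge p^b/2$ for all $m$ and $N$.

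\paragraph{Column distances.}
The sequence $d_L(C)$ is non-decreasing. It is bounded if and only if $C$ contains a nonzero polynomial vector: in one direction apply K\"onig's lemma, and in the other divide the vector by a power of $z$. Under the hypothesis, every limit point $C$ has $d_L(C)\to\infty$. The hyperplane $C$ then contains no nonzero rational code $K$, so $\dim(K\cap C)=\dim K-1\le\frac{n-1}{n}\dim K$. Thus $C$ is balanced.

Finally, let $n=2$. Every code agrees to order $m+1$ with a code of memory at most $m$. The optimum profiles are therefore the prefixes of a single sequence $(d_L^*)$, and it suffices to show that this sequence is unbounded. Suppose it is constant from $L_0$ on. Take a code whose profile is optimum up to $L_0$. After possibly swapping the coordinates, it is generated by some $(1,a)$ with $a\in\OO$. Change the coefficients of $a$ from index $L_0$ on so that $a\notin\F(z)$. The new profile is the same up to $L_0$, and is non-decreasing and unbounded. It is thus lexicographically larger than $(d_L^*)$, a contradiction.\qed

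\section{Proof of \thmref{thm:taps}}\label{app:taps}

Let $a=\sum_{j\ge0}z^{2^j}$, so that $a^2+a=z$ and $a\notin\F(z)$. Let $C$ be generated by $(1,a)$, with parity-check matrix $P=(a,1)$. All entropies below refer to $C$ and the channel $W_\eta$ with $\eta=\gamma/2$. Its capacity is at least $(1+\gamma)/2$, so $h\le1-\gamma$.

We need two observations. First, put $\pi=\Pr(S_i=1\mid S_{<i},Y)$. Since $h_2(\pi)\ge1-|1-2\pi|$,
\[
\Delta_i^1(1)=\E|1-2\pi|\ge1-\sigma_i\ge1-h\ge\gamma .
\]
So \lemref{lem:tail} applies with $T=1$ and $c=\gamma$. Second, suppose that $af+g\equiv0\bmod z^{2L}$ for polynomials $f,g$ of degree less than $L$. Then
\[
(af+g)\big((a+1)f+g\big)=zf^2+fg+g^2
\]
is a polynomial of degree less than $2L$ which is divisible by $z^{2L}$. It vanishes, and since $a\notin\F(z)$ we get $f=g=0$. Thus $(S_{<L},U_{<L})$ determines $X_{<L}$, and
\begin{equation}\label{eq:exact}
E_L(C)=\sum_{i<L}H(U_i\mid U_{<i},S_{<L},Y).
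\end{equation}

Put $\epsilon=\gamma\delta/2$ and $s_0=\lceil512/(\gamma^2\epsilon^4)\rceil$, and let $B$ be a power of two in $[4/\epsilon,8/\epsilon)$. We claim that $h-\sigma_{B^{s_0}}\le\epsilon$. Suppose not, fix $0\le s<s_0$, and put $L=B^{s+1}/2$. Then $E_L(C)>\epsilon L$, while the terms $i<B^s$ in \eqref{eq:exact} contribute at most $B^s\le\epsilon L/2$. So some term with $B^s\le i<L$ exceeds $\epsilon/2$. Since $h_2(q)\le2\sqrt q$, \lemref{lem:tail} gives $q\ge\epsilon^2/16$ and
\[
\sigma_{B^{s+1}}-\sigma_{B^s}~\ge~\sigma_{L+i}-\sigma_i~\ge~\gamma^2\epsilon^4/512 .
\]
Summing over $s$ yields $\sigma\ge1$, which contradicts $\sigma\le h<1$.

By the claim, $\ell=B^{s_0+1}$ satisfies $E_\ell(C)\le B^{s_0}+\epsilon\ell\le\gamma\delta\ell$. If $c_0$ is large enough then $2^J\ge\ell$, so $C'$ agrees with $C$ to order $\ell$. By \eqref{eq:area} and \eqref{eq:monotone}, $\err(C',N)\le E_\ell(C)/(\gamma\ell)\le\delta$ for all $N\ge 2^J$.\qed

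\section{Proof of \thmref{thm:exponential}}\label{app:exponential}

Let $\mu$ be the output law of $W$ under a uniform input, and let $w_x\le2$ be the density of $W(\cdot\mid x)$ with respect to $\mu$. Since $\capa(W)>0$, the Bhattacharyya parameter $\zeta=\int\sqrt{w_0w_1}\,d\mu$ is less than $1$. The channel $W'=(1-\eta)W+\eta\mu$ is BMS, with capacity at least $(1-\eta)\capa(W)-h_2(\eta)$. Fix $\eta>0$ for which this exceeds $R$, and put
\[
\beta_0=-\alpha\log\big(1-\eta(1-\zeta)/2\big)>0 .
\]
By \eqref{eq:equivocation} for $W'$, we can fix $T$ with $E_T(C)+1\le\beta_0T/2$.

We first decode a single frame. Let $X$ be uniform on $(\F^n)^m$, and suppose that the decoder is given the coset $X+C'_m$ and the outputs $O$ of $W$. It replaces each output, independently with probability $\eta$, by a fresh sample from $\mu$. Let $A$ be the set of replaced positions, and let $Y$ be the result, which is an output of $W'$.

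\paragraph{A short list.}
Cut each word into $s=\lfloor m/T\rfloor$ segments of $T$ frames and a remainder. Give a possible value $v$ of a segment the cost
\[
-\log\Pr\big(\text{segment}=v\mid\text{segment}\in v+C_T,~\text{its part of }Y\big),
\]
where the cost is infinite if $v$ has zero likelihood. Let $\lambda(x)$ be the total cost of the segments of $x$. If two words in the same coset of $C'_m$ agree on their first $j$ segments, then their next segments lie in the same coset of $C'_T=C_T$. Summing over the segments from last to first therefore gives $\sum_{x\in X+C'_m}2^{-\lambda(x)}\le2^{nT}$, where the factor $2^{nT}$ accounts for the remainder. Hence the list
\[
\mathcal L=\{x\in X+C'_m:\lambda(x)\le(E_T(C)+1)s\}
\]
has at most $2^{nT+\beta_0m/2}$ members. Moreover, $\lambda(X)$ is a sum of $s$ i.i.d.\ nonnegative costs, each with mean $E_T(C)$ and with $\E\,2^{\text{cost}}\le2^{nT}$. By Chernoff's bound, $\Pr(X\notin\mathcal L)\le2^{-\beta_1s}$ for some $\beta_1>0$ depending only on $C_T$ and $W'$.

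\paragraph{Choosing from the list.}
The decoder returns the first frame of a word $x\in\mathcal L$ which maximizes $\prod_{j\in A}w_{x^j}(O^j)$. Condition on $(X,Y)$, which determines $\mathcal L$. The events $\{j\in A\}$ are then independent, with probabilities
\[
\frac{\eta}{\eta+(1-\eta)w_{X^j}(Y^j)}\ge\frac\eta2 .
\]
Given $A$ as well, the outputs $O^j$ for $j\in A$ are independent with laws $W(\cdot\mid X^j)$. A word $x\in\mathcal L$ with a wrong first frame differs from $X$ in at least $d_m(C')\ge\alpha m$ positions. By Markov's inequality for the square root of the likelihood ratio, it scores at least as high as $X$ with conditional probability at most
\[
\prod_{j:\,x^j\ne X^j}\big(1-(1-\zeta)\Pr(j\in A\mid X,Y)\big)~\le~2^{-\beta_0m}.
\]
The total error is thus at most $2^{-\beta_1\lfloor m/T\rfloor}+2^{nT-\beta_0m/2}$. For suitable $\beta>0$ and $m_0$, this is at most $2^{-\beta m}$ whenever $m\ge m_0$.

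The MAP rule for the first frame, with random tie-breaking, does at least as well. By symmetry, its error probability is the same for every transmitted word in every coset. Now, once the first $t$ frames of a codeword are known, the next $m$ frames lie in a known coset of $C'_m$. Decoding the frames in order and taking a union bound proves the first claim.

\paragraph{Uniformity for $k=n-1$.}
Let $\mathcal K$ be the set of codes of dimension $n-1$ with $d_L\ge\alpha L$ for all $L$. It is compact, and its members are balanced by Appendix~\ref{app:examples}. For $C\in\mathcal K$, the codes which agree with $C$ to the order $T=T(C)$ found above form an open neighborhood of $C$. Finitely many of these neighborhoods cover $\mathcal K$. For large $m$, they also cover every code with $d_L\ge\alpha L$ for all $L\le m$, since otherwise a sequence of uncovered codes would have a limit point in $\mathcal K$. It remains to take the smallest $\beta$, and a sufficiently large $m_0$, over this finite cover.\qed

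\end{document}
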